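\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\renewcommand\P{{\mathbf P}}
\newcommand\E{{\mathbf E}}
\newcommand\eps{\varepsilon}
\newcommand\tr{\operatorname{trace}}
\newcommand\diag{\operatorname{diag}}
\newcommand\gap{\operatorname{gap}}
\newcommand\Df{{\mathcal D}}
\newcommand\Vc{{\mathsf{Vec}}}
\newcommand\Rw{{\mathsf{Row}}}
\newcommand\HS{{\mathrm{HS}}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Weyl's formula at every polynomial scale]{Random matrices: Weyl's formula and coupling of the spectrum at every polynomial scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

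\begin{abstract}
Let $M$ be an $n\times n$ real Wigner matrix whose entries have stretched exponential tails, for instance a random sign matrix. We show that the joint law of all $n$ eigenvalues is universal at every polynomial resolution, in the following sense. For any fixed $A\ge3$, the probability that the spectrum falls in a typical cube of side $n^{-A}$ is given by Weyl's formula for the GOE, up to a factor $\exp(O(n^{1-c}))$. Neither smoothness nor matching of higher moments is assumed.

We also couple $M$ with a GOE matrix so that all but $n^{1-c}$ of their gaps agree to within $n^{-A}$. If four moments match, the same holds for the eigenvalues themselves, and the fourth moment condition is necessary. The main new ingredient is an induction on scales for the entropy of the eigenbasis.
\end{abstract}

\maketitle

\noindent{\it Key words: Random matrices, joint eigenvalue distribution, entropy, coupling, four moment theorem.}

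\section{Introduction}

We study the joint distribution of all the eigenvalues of the following ensembles.

\begin{definition}[Wigner matrices]
A \emph{Wigner matrix} is a random real symmetric $n\times n$ matrix $M$ whose entries on and above the diagonal are independent, such that
\begin{itemize}
\item the off-diagonal entries are copies of a variable $\xi$ with $\E\xi=0$ and $\E\xi^2=1$;
\item the diagonal entries are copies of a variable $\tilde\xi$ with $\E\tilde\xi=0$;
\item for some $C>0$ and all $t\ge C$, both $\P(|\xi|\ge t^C)$ and $\P(|\tilde\xi|\ge t^C)$ are at most $e^{-t}$.
\end{itemize}
We write $\lambda(M)=(\lambda_1\le\dots\le\lambda_n)$ for its spectrum.
\end{definition}

For the \emph{Gaussian orthogonal ensemble} (GOE), which we always denote by $G$, the variables $\xi,\tilde\xi$ are normal with variances $1,2$. By \emph{Weyl's formula}, $\lambda(G)$ has the density
\begin{equation}\label{weyl}
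q(x):=\mathcal Z_n^{-1}e^{-|x|^2/4}\prod_{k<l}(x_l-x_k)\quad\text{on }\{x_1\le\dots\le x_n\}.
\end{equation}
For a general Wigner matrix no such formula is available. When the entries are random signs, the spectrum takes only finitely many values.

Many consequences of \eqref{weyl} are nevertheless known to be universal. The Four Moment Theorem of Tao and Vu \cite{TV} compares a bounded number of eigenvalues of two ensembles, at a scale slightly below the mean spacing $n^{-1/2}$. In \cite{TVnec}, the starting point of this paper, they proved a localization bound for each eigenvalue and showed that the fourth moment moves the means $\E\lambda_k$ at the scale of the spacing. Essentially optimal localization was then obtained by Erd\H os, Yau and Yin \cite{EYY}, and the shift of the mean was computed by Landon and Sosoe \cite{LS}. The law of a single bulk gap depends on only two moments \cite{EY}.

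Less is known far below the mean spacing, or for many eigenvalues at once. Bourgade \cite{Bou} proved universality of the extreme gaps under a smoothness hypothesis. Zhang \cite{Zh} compared resolvents down to $n^{-1/2+\eps}$ times the mean spacing, allowing atomic distributions with sufficiently many atoms. Closest in spirit to this paper is a theorem of Chen and Li \cite{CL}. They show that if polynomials of logarithmic degree cannot distinguish an ensemble from GOE, then its whole spectrum is close to that of GOE in total variation once Gaussian noise of order one is added to the entries.

Our first main result is that Weyl's formula itself is universal, to exponential order, at every polynomial scale. For $\delta>0$ and $x\in\R^n$, let $p_\delta(x)$ be the probability that $\lambda(M)$ lies in the same cell of the grid $\delta\Z^n$ as $x$. Gaps below $\delta$ cannot be resolved at this scale, so we compare $p_\delta$ with
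$$q_\delta(x):=\mathcal Z_n^{-1}e^{-|x|^2/4}\prod_{k<l}\max(|x_l-x_k|,\delta),\qquad x\in\R^n.$$

\begin{theorem}[Weyl's formula for Wigner matrices]\label{thm-weyl}
Let $M$ be a Wigner matrix, let $A\ge3$ and let $\delta=n^{-A}$. There is $c>0$ such that, for all large $n$,
$$\E\left|\log\frac{p_\delta(\lambda(M))}{\delta^n\,q_\delta(\lambda(M))}\right|\le n^{1-c}.$$
\end{theorem}

For example, take a typical symmetric sign matrix, with spectrum $x$. The number of symmetric sign matrices having the same rounded spectrum is $2^{n(n+1)/2}\delta^nq_\delta(x)e^{o(n)}$.

The second result is a strong approximation theorem. Write $\gap_k(x):=x_{k+1}-x_k$.

\begin{theorem}[Coupling of the gaps]\label{thm-gaps}
Let $M$ be a Wigner matrix and let $A\ge1$. There is $c>0$ such that, for all large $n$, one can couple $M$ and $G$ so that with probability at least $1-n^{-c}$,
$$|\gap_k(\lambda(M))-\gap_k(\lambda(G))|\le n^{-A}$$
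for all but at most $n^{1-c}$ indices $k$.
\end{theorem}

The fourth moment reappears if one wants to match the eigenvalues themselves.

\begin{theorem}[Four moment coupling]\label{thm-four}
Let $M$ be a Wigner matrix with $\E\xi^3=0$, $\E\xi^4=3$ and $\E\tilde\xi^2=2$, and let $A\ge1$. There is $c>0$ such that, for all large $n$, one can couple $M$ and $G$ so that with probability at least $1-n^{-c}$,
$$|\lambda_k(M)-\lambda_k(G)|\le n^{-A}$$
for all but at most $n^{1-c}$ indices $k$. Conversely, any Wigner ensemble for which this conclusion holds has $\E\xi^4=3$ and $\E\tilde\xi^2=2$.
\end{theorem}

We deduce all three theorems from an estimate on the relative entropy $D(\cdot\|\cdot)$. The term \emph{rigid} is defined in \eqref{rigid} below.

\begin{theorem}[Entropy bound]\label{thm-ent}
Let $M$ be a Wigner matrix and let $A\ge1$. There is $c>0$ such that, for all large $n$, one can couple $M$ with an ordered rigid random vector $\lambda^*$ satisfying
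$$\P\big(\|\lambda^*-\lambda(M)\|_\infty>n^{-A}\big)\le n^{-9},\qquad D(\lambda^*\,\|\,q)\le n^{1-c}.$$
\end{theorem}

Localization alone gives the bound $n^{1+o(1)}$, which does not rule out a deterministic spectrum. The bound $n^{1-c}$ says that on average each eigenvalue loses only $o(1)$ bits of randomness relative to GOE, however large $A$ is. We know of no earlier estimate of this kind for a discrete ensemble at arbitrary polynomial precision.

The difficulty is that a discrete matrix has no small perturbations. Changing one entry moves each eigenvalue by about $1/n$, so Taylor expansion in the entries is useless for functions oscillating at scale $n^{-A}$. Instead we play two statements about the eigenvector matrix $U$ against each other. The first is that $U^Ty$ looks Gaussian at resolution $\sigma$, where $y$ is an independent vector of copies of $\xi$. The second is that the rows of $\sqrt nU$ look Gaussian at resolution $\sigma$. The first statement, applied to a minor, implies the second. Conversely, changing a coordinate of $y$ adds a row of $U$ to $U^Ty$, and this row has entries of size $n^{-1/2}$. So the second statement implies the first at a resolution \emph{finer by a power of $n$}.

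We carry out this induction in Section \ref{sec-smooth}. It lets us treat a few rows of $M$ as Gaussian. In Section \ref{sec-ent} we show that this suffices, using a flow that moves the spectrum while fixing a minor. The couplings are built in Section \ref{sec-couple}.

Several ideas are borrowed. The use of relative entropy and of the convexity of $-\log q$ to control gaps goes back to Erd\H os, Schlein and Yau \cite{ESY}. Entropy was used to prove Gaussian behaviour of eigenvectors by Backhausz and Szegedy \cite{BS}. Our treatment of side information is in the spirit of Nisan and Zuckerman \cite{NZ}. Other sources are named where they are used.

Our exponent $c$ depends on $A$, and we do not try to optimize it. In Section \ref{sec-arith} we show that for integer matrices the exceptional indices in Theorem \ref{thm-gaps} cannot be removed, and that the error in Theorem \ref{thm-weyl} is at least of order $\log n$. We conjecture there that $\log n$ is the true order.

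{\it Notation.} The dimension $n$ is large. Constants may depend on $\xi,\tilde\xi$ and on fixed exponents. Put $\varphi:=(\log n)^{\log\log n}$, and write $X\prec Y$ if $|X|\le\varphi^CY$ for a constant $C$. An event has \emph{overwhelming probability} if it fails with probability $O_B(n^{-B})$ for every $B$. We discard such failure events in expectations of quantities with polynomially bounded moments. The letter $g$ denotes a standard Gaussian vector or rectangular matrix, independent of everything else. We write $H$ for Shannon entropy, $h$ for differential entropy and $W_2$ for the quadratic Wasserstein distance.

Given $M$, we choose $U$ uniformly among the orthogonal matrices with $M=U\diag(\lambda(M))U^T$. Its columns are $u_k$ and its rows are $r_j$; the rows are exchangeable. We write $U_S$ for the submatrix with rows in $S$, and $U^I$ for the submatrix with columns in $I$.

\section{Preliminaries}

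\subsection{Rigidity}
Let $\rho_{sc}(t):=\frac1{2\pi}(4-t^2)_+^{1/2}$, and define $\gamma_k\in[-2\sqrt n,2\sqrt n]$ by $\int_{-2}^{\gamma_k/\sqrt n}\rho_{sc}=k/n$. Then $\gap_k(\gamma)\ge\pi n^{-1/2}$. Put $\hat k:=\min(k,n+1-k)$. A vector $x\in\R^n$, ordered or not, is \emph{rigid} if
\begin{equation}\label{rigid}
|x_k-\gamma_k|\le\varphi^Cn^{-1/6}\hat k^{-1/3}\quad\text{for all }k.
\end{equation}
Here $C$ is a large constant, which we may increase finitely many times. A rigid vector obeys $|x-\gamma|\prec1$ and
\begin{equation}\label{count}
\#\{k:x_k\le z\}-n\int_{-\infty}^{z/\sqrt n}\rho_{sc}\prec1\quad\text{for all }z\in\R.
\end{equation}
By \cite[Theorems 2.1 and 2.2]{EYY}, with overwhelming probability $\lambda(M)$ is rigid and $u_k(j)\prec n^{-1/2}$ for all $j,k$. Apply Hoeffding's inequality for sampling without replacement to the exchangeable rows of $U$. For any fixed set $S$ of size $m$, this gives
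\begin{equation}\label{sample}
\max_{k,l}\Big|\frac nm(U_S^TU_S)_{kl}-\mathbf 1_{k=l}\Big|\prec m^{-1/2}
\end{equation}
with overwhelming probability. This relabelling argument is from \cite{BKY}; see also \cite{HK}.

\begin{lemma}[Energy of rigid vectors]\label{energy}
Let $\delta=n^{-B}$ with $B\ge1$ fixed. If $x,x'$ are rigid, then
$$\log q_\delta(x)-\log q_\delta(x')\prec\#\{k:x_k\ne x'_k\},\qquad\log q_\delta(x)\ge-\varphi^Cn.$$
If $x$ is also ordered and $0<\theta\le1/2$, then $x^\theta:=(1-\theta)x+\theta\gamma$ is rigid, has all gaps at least $\theta n^{-1/2}$, and obeys $q(x^\theta)\ge\exp(-\varphi^C\theta n)\,q(x)$.
\end{lemma}

\begin{proof}
Let $|z|\le2\sqrt n+\varphi^Cn^{-1/6}$. The function $t\mapsto\log\max(|z-t|,\delta)$ has variation $O(\log n)$ on $[-3\sqrt n,3\sqrt n]$. By \eqref{count},
$$\sum_l\log\max(|z-x_l|,\delta)-n\int\log|z-\sqrt nt|\,\rho_{sc}(t)\,dt\prec1.$$
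The semicircle law has logarithmic potential
$$\int\log|s-t|\,\rho_{sc}(t)\,dt=s^2/4-1/2+O((|s|-2)_+^{3/2}).$$
So the sum equals $z^2/4$ plus a quantity depending only on $n$, up to an error $\prec1$. Hence changing one coordinate within the box \eqref{rigid} changes $\log q_\delta$ by $\prec1$, which is the first claim.

The box has volume at most $1$ and $q$-measure at least $1/2$, and $q\le q_\delta$. Thus $q_\delta\ge1/2$ at some point of the box, and the second claim follows from the first. Finally, $q$ is log-concave and $q(\gamma)=q_\delta(\gamma)\ge e^{-\varphi^Cn}q(x)$, which gives the bound on $q(x^\theta)$.
\end{proof}

Suppose $\lambda(M)$ is rigid, and cut $\{1,\dots,n\}$ into \emph{clusters} $I$ at every gap of size at least $n^{-1/2}$. By \eqref{count}, $|I|\le|I|/\pi+\varphi^C$, so $|I|\prec1$. Let $\mathcal C_I$ be the boundary of the complex $\frac12n^{-1/2}$-neighbourhood of the convex hull of $\{\lambda_k:k\in I\}$. This contour has length $\prec n^{-1/2}$ and stays at distance at least $\frac12n^{-1/2}$ from the spectrum. By \eqref{count}, $\sum_k|\lambda_k-w|^{-1}\prec\sqrt n$ for $w\in\mathcal C_I$.

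\begin{lemma}[Perturbation of clusters]\label{cluster}
Suppose $\lambda(M)$ is rigid. Let $V$ be a real $n\times d$ matrix with $|V^Tu_k|^2\prec d/n$ for all $k$. Let $T$ be a complex $d\times d$ matrix with $d\|T\|\le\varphi^{-C}\sqrt n$, where $C$ is large. For $w\in\mathcal C_I$ put $R:=(M-w)^{-1}$. Then
$$\|V^TRV\|\prec d/\sqrt n,\qquad\|(U^I)^TRV\|\prec\sqrt d.$$
Moreover $R_T:=(M+VTV^T-w)^{-1}$ exists, has norm at most $n^2$, and equals $R-RVT'V^TR$ with $\|T'\|\le2\|T\|$.
\end{lemma}

\begin{proof}
The two displayed bounds follow from the spectral decomposition of $R$. For the rest, take $T'=T(1+V^TRVT)^{-1}$.
\end{proof}

\subsection{Entropy and transport}
We use the following standard facts about laws on $\R^d$ with finite second moment. Facts (a) and (b) can be found in \cite{OV,Vil}, and (c) in \cite{Mar}. Let $\mathcal N$ be the standard Gaussian law.

\begin{itemize}
\item[(a)] (McCann; Otto--Villani) The entropy $h$ is concave along $W_2$ geodesics. One has $D(\mu\|\mathcal N)-D(\mu'\|\mathcal N)\le W_2(\mu,\mu')\sqrt{\mathcal I(\mu)}$, where $\mathcal I$ is the Fisher information relative to $\mathcal N$. The same holds with Lebesgue measure in place of $\mathcal N$. The Lebesgue Fisher information of $X+\sigma g$ is at most $d/\sigma^2$, so
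\begin{equation}\label{cont}
|h(X+\sigma g)-h(X'+\sigma g)|\le\sigma^{-1}\big(d\,\E|X-X'|^2\big)^{1/2}.
\end{equation}
\item[(b)] (Talagrand; Otto--Villani) One has $W_2(\mu,\mathcal N)^2\le2D(\mu\|\mathcal N)$. If $\mu_t$ is the Ornstein--Uhlenbeck evolution of $\mu$, then $W_2(\mu,\mu_t)^2=O(tD(\mu\|\mathcal N))$.
\item[(c)] (Marton) Any law $\mu$ can be coupled with any product law $\mu'$ so that the expected number of unequal coordinates is at most $\sqrt{dD(\mu\|\mu')/2}$.
\item[(d)] For $\sigma_0<\sigma_1$, the difference $h(X+\sigma_1g|Z)-h(X+\sigma_0g|Z)$ lies in $[0,d\log(\sigma_1/\sigma_0)]$, and it does not decrease when $Z$ is enlarged. Indeed it is the conditional mutual information between $X+\sigma_0g+(\sigma_1^2-\sigma_0^2)^{1/2}g'$ and the independent Gaussian $g'$.
\end{itemize}
If $\E|X|^2\le n^{O(1)}$, then rounding $X$ to a grid of mesh $n^{-O(1)}$ gives a variable of Shannon entropy $O(d\log n)$.

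If $\E|X|^2=d$ and $Z$ is discrete, we define the \emph{deficit at resolution $\sigma$} by
$$\Df_\sigma(X|Z):=\frac d2\log\big(2\pi e(1+\sigma^2)\big)-h(X+\sigma g|Z).$$
This is the mean relative entropy of the conditional law of $X+\sigma g$ with respect to $N(0,(1+\sigma^2)\mathrm{Id})$. Hence it is non-negative and non-increasing in $\sigma$. It does not increase under orthogonal projections, and it is superadditive over disjoint blocks of coordinates, provided that the projections and blocks are normalized in the same way. Also
\begin{equation}\label{side}
\Df_\sigma(X|Z)\le\Df_\sigma(X)+H(Z).
\end{equation}

The next inequality is due to Rio in dimension one and to Bo{\l}botowski and Bouchitt\'e \cite{BB} in general. We include a proof because we also need the gradient bound.

\begin{lemma}[Duality for $W_2$]\label{dual}
For any $\mu,\mu'$ there is a function $F$ with $1$-Lipschitz gradient such that
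$$\int|\nabla F|^2\,d\mu\le W_2(\mu,\mu')^2\le4\int F\,d(\mu'-\mu).$$
\end{lemma}

\begin{proof}
An optimal coupling $(x,y)$ has $y\in\partial\psi(x)$ for a convex function $\psi$. The function $\psi_1(w):=\inf_z(\psi(z)+|w-z|^2/2)$ is convex, has $1$-Lipschitz gradient, and obeys $\nabla\psi_1(x+y)=y$. Put $F(z):=(\psi_1(2z)-|z|^2)/2$. Then $\nabla F$ is $1$-Lipschitz, and it equals $(y-x)/2$ at $(x+y)/2$. Hence $|\nabla F(x)|\le|y-x|$ and $F(y)-F(x)\ge|y-x|^2/4$.
\end{proof}

\section{Smoothness in the eigenbasis}\label{sec-smooth}

In this section $Z$ is an arbitrary discrete random variable, jointly distributed with $(M,U)$. The vector $y\in\R^n$ consists of independent copies of $\xi$ and is independent of $(M,U,Z)$. We set
$$Y:=U^Ty=\sum_jy_jr_j.$$
For $a>0$ consider the following two assertions.

\begin{itemize}
\item[$\Vc(a)$:] There is $c>0$ such that, for all large $n$ and all $Z$ with $H(Z)\le n^{1+c}$, one has $\Df_{n^{-a}}(Y|Z)\le n^{1-c}$.
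\item[$\Rw(a)$:] There is $c>0$ such that, for all large $n$, all $Z$ with $H(Z)\le n^{1+c}$ and all $1\le k\le n^c$, the average of $\Df_{n^{-a}}(\sqrt nU_S|Z)$ over the sets $S$ of size $k$ is at most $n^{1-c}$.
\end{itemize}
Both remain true if $a$ or $c$ is decreased.

\begin{proposition}[Smoothness at every scale]\label{allscales}
The assertion $\Vc(a)$ holds for every $a>0$.
\end{proposition}

This follows by iteration from three statements, which we prove in turn:
\begin{itemize}
\item[(i)] $\Vc(1/200)$ holds;
\item[(ii)] $\Vc(a)$ implies $\Rw(a')$ whenever $0<a'<a$;
\item[(iii)] $\Rw(a)$ implies $\Vc(a+1/3)$.
\end{itemize}

In (i) and (iii) we bound entropy by the error in Stein's identity, an idea from \cite{LNP}. Let $\mathcal F_\sigma$ be the class of functions $F(x)=\E F_0(x+\sigma g)$ with $\nabla F_0$ $1$-Lipschitz. For such $F$ we have $\|\nabla^2F\|\le1$, and $\nabla^2F$ is $\sigma^{-1}$-Lipschitz in operator norm. Also $\Delta F(x)=\sigma^{-1}\E\,g\cdot\nabla F_0(x+\sigma g)$ is $\sqrt n/\sigma$-Lipschitz. Define
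$$\mathcal S_\sigma:=\E\sup_{F\in\mathcal F_\sigma}\big|\E[\Delta F(Y)-Y\cdot\nabla F(Y)\,|\,Z]\big|.$$
To bound $\mathcal S_\sigma$, it suffices to bound $\E[\Delta F(Y)-Y\cdot\nabla F(Y)]$ for $F\in\mathcal F_\sigma$ depending on $Z$. Since $\E[Y|Z]=0$, we may assume that $\nabla F(0)=0$.

\begin{lemma}[Entropy from Stein's identity]\label{stein}
If $n^{-1}\le\sigma\le1$, then $\Df_\sigma(Y|Z)\prec1+\sqrt{n\mathcal S_\sigma}$.
\end{lemma}

\begin{proof}
Put $\sigma_t^2:=e^{2t}-1$ and $Y_t:=e^{-t}(Y+\sigma_tg)$. Let $\mu_t$ be the law of $Y_t$ given $Z$, so that $\Df_{\sigma_t}(Y|Z)=\E D(\mu_t\|\mathcal N)$.

Suppose that $\sigma_t\ge\sigma$, and let $F_0$ be given by Lemma \ref{dual} for $\mu_t,\mu_{2t}$. For $s\ge t$, the function $F_s(x):=\E F_0(e^{-s}(x+\sigma_sg))$ lies in $\mathcal F_\sigma$, and
$$\frac d{ds}\int F_0\,d\mu_s=\E[\Delta F_s(Y)-Y\cdot\nabla F_s(Y)\,|\,Z].$$
Hence $\E W_2(\mu_t,\mu_{2t})^2\le4t\mathcal S_\sigma$. Since $\mu_t$ has second moment $n$, we have $\mathcal I(\mu_t)\le n/(1-e^{-2t})-n\le n/2t$. Fact (a) gives
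$$\Df_{\sigma_t}(Y|Z)-\Df_{\sigma_{2t}}(Y|Z)\le\sqrt{2n\mathcal S_\sigma}.$$
After $O(\log n)$ doublings we reach $t\ge\log n$, where $\Df_{\sigma_t}(Y|Z)\le\frac n2\log(1+\sigma_t^{-2})\le1$.
\end{proof}

\subsection{Proof of (i)}

We first show that limited information does not allow one to guess the eigenvectors.

\begin{lemma}[Unpredictability]\label{unpred}
Let $B$ be a discrete random $n\times n$ matrix, jointly distributed with $(M,U)$, with $\|B\|_\HS^2\le n$ and $H(B)\le n^{3/2}$. Then $\E\tr(U^TB)\prec n^{23/24}$.
\end{lemma}

\begin{proof}
Apply (c) to the law of $M$ given $B$. This gives a copy $M'$ of $M$ that is independent of $B$ and differs from $M$ in $O(n^{7/4})$ entries on average. Thus $\E\|M-M'\|_\HS^2\prec n^{7/4}$.

Let $\eta:=n^{5/12}$, and let $\Pi_k$ be the spectral projection of $M'$ for $[\gamma_k-\eta,\gamma_k+\eta]$. Since $(M'-\gamma_k)u_k=(M'-M)u_k+(\lambda_k-\gamma_k)u_k$, we have
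$$\E\sum_k|(1-\Pi_k)u_k|^2\prec n^{7/4}/\eta^2=n^{11/12}.$$
The matrix $\E\Pi_k$ commutes with all permutation matrices and has trace $\prec\eta\sqrt n$. Hence, on the orthogonal complement of $e:=n^{-1/2}(1,\dots,1)$, it has norm $\prec n^{-1/12}$.

Replacing $B$ by $(1-ee^T)B$ changes $\tr(U^TB)$ by at most $\sqrt n$, so we may assume that the columns $\beta_k$ of $B$ are orthogonal to $e$. By independence, $\E\sum_k|\Pi_k\beta_k|^2\prec n^{11/12}$. Now use
$$|\tr(U^TB)|\le\sum_k|\Pi_k\beta_k|+\sum_k|\beta_k|\,|(1-\Pi_k)u_k|$$
and the Cauchy--Schwarz inequality.
\end{proof}

Let $H(Z)\le n^{5/4}$ and $\sigma=n^{-1/200}$, and let $F\in\mathcal F_\sigma$ depend on $Z$. Let $\xi^*$ be an independent variable with the zero-bias law \cite{GR}, so that $\E\xi f(\xi)=\E f'(\xi^*)$. It also has stretched exponential tails. Let $J$ be an independent uniform index, and put $r:=r_J$ and $s:=\xi^*-y_J$. Since the $r_j$ form an orthonormal basis,
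\begin{equation}\label{zb}
\E[\Delta F(Y)-Y\cdot\nabla F(Y)]=n\,\E\,r^T\big(\nabla^2F(Y)-\nabla^2F(Y+sr)\big)r.
\end{equation}
At a cost of $O(1)$, we replace $Y$ on the right by its rounding $\hat Y$ to mesh $n^{-10}$. Let $\nu$ be the law of $(r,s)$ given $(Z,\hat Y)$. Then $\int rr^T\,d\nu=\mathrm{Id}/n$, so
\begin{equation}\label{iso}
\iint(r\cdot r')^2\,d\nu\,d\nu=1/n.
\end{equation}

Put $L:=n^{1/4}$, and call $r$ \emph{popular} if $\nu\{(r',s'):|r\cdot r'|>n^{-1/48}\}>e^{-L}$. We claim that
\begin{equation}\label{pop}
\P(r\text{ is popular})\prec n^{-1/48}.
\end{equation}
To see this, draw a list of $\lceil e^L\rceil$ independent samples $r'$ from $\nu$, as a function of $(Z,\hat Y)$ and of auxiliary independent randomness. Among the members of the list and their negatives, let $b_j$ maximize $r_j\cdot b_j$. If $r_j$ is popular, then $r_j\cdot b_j>n^{-1/48}$ with probability at least $1/2$. So we can fix the auxiliary randomness in such a way that
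$$\E\sum_jr_j\cdot b_j\ge\tfrac12n^{47/48}\,\P(r\text{ is popular}).$$
The matrix with rows $b_j$ now has entropy at most $H(Z)+H(\hat Y)+O(nL)\le n^{3/2}$, and Lemma \ref{unpred} gives \eqref{pop}.

Let $\nu'$ be the restriction of $\nu$ to the pairs with $r$ unpopular and $|s|\le\varphi$. By \eqref{pop}, the remaining pairs contribute $\prec n^{47/48}$ to \eqref{zb}. Put $\ell_v(g):=\exp(v\cdot g/\sigma-|v|^2/2\sigma^2)-1$. Then
$$\nabla^2F(\hat Y+v)-\nabla^2F(\hat Y)=\E_g\big[\ell_v(g)\nabla^2F_0(\hat Y+\sigma g)\big],$$
and $\E_g\ell_v\ell_{v'}=e^{v\cdot v'/\sigma^2}-1$. As $\|\nabla^2F_0\|_\HS^2\le n$, the Cauchy--Schwarz inequality and \eqref{iso} give
\begin{align*}
\Big|\int r^T\big(\nabla^2F(\hat Y+sr)&-\nabla^2F(\hat Y)\big)r\,d\nu'\Big|^2
\le n\,\E_g\Big\|\int\ell_{sr}(g)\,rr^T\,d\nu'\Big\|_\HS^2\\
&=n\iint\big(e^{ss'\,r\cdot r'/\sigma^2}-1\big)(r\cdot r')^2\,d\nu'\,d\nu'\\
&\le2\varphi^2n^{-1/48}\sigma^{-2}+ne^{\varphi^2/\sigma^2-L}\prec n^{-1/100}.
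\end{align*}
Thus $\mathcal S_\sigma\prec n^{1-1/200}$, and Lemma \ref{stein} proves (i).

\subsection{A regularized matrix}\label{sec-reg}

The following construction is used both in (ii) and in Section \ref{sec-ent}. Assume $\Vc(a)$, with a constant $c\le\min(a,1/4)$. Fix $0<b\le c/4$ and put
$$m:=\lfloor n^b\rfloor,\quad S:=\{1,\dots,m\},\quad\sigma:=(n-m)^{-a},\quad\tau:=n^{-a-20}.$$
Write
$$M=\begin{pmatrix}K&X^T\\X&M^\circ\end{pmatrix},\qquad M^\circ=U^\circ\diag(\mu)(U^\circ)^T,$$
where $K$ is $m\times m$, and $U^\circ$ is chosen from the Wigner matrix $M^\circ$ in the usual way. Let $\hat\mu$ be the rounding of $\mu$ to mesh $\tau$. If $\mu$ is not rigid, we round the classical locations instead. Set
$$\tilde\mu_l:=\hat\mu_l+\tau(3l+\upsilon_l),\qquad\tilde X:=X+\sigma g,\qquad\tilde K_{ij}:=K_{ij}+\tau\upsilon_{ij},$$
where the $\upsilon_l$ and the $\upsilon_{ij}=\upsilon_{ji}$ are independent and uniform on $[0,1]$. Let $\tilde M$ be obtained from $M$ by replacing $(\mu,X,K)$ with $(\tilde\mu,\tilde X,\tilde K)$, and let $\tilde U$ be its eigenvector matrix.

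The triple $(\tilde\mu,(U^\circ)^T\tilde X,\tilde K)$ determines $\tilde M$ up to an orthogonal conjugation fixing the first $m$ coordinates. Let $\mathsf P$ be its law. Let $\mathsf Q$ be the law of the unregularized triple $(\mu,(U^\circ)^TX,K)$ for GOE. Under $\mathsf Q$ the three components are independent, and the second is standard Gaussian. Let $f$ be the density of the first marginal of $\mathsf P$ with respect to that of $\mathsf Q$.

\begin{lemma}[The first rows are nearly Gaussian]\label{reg}
We have $D(\mathsf P\|f\mathsf Q)\le n^{1-c/2}$ and $D(\mathsf P\|\mathsf Q)\prec n$.
\end{lemma}

\begin{proof}
Let $Y_1,\dots,Y_m$ be the columns of $(U^\circ)^TX$, and let $\hat Y_j$ be their roundings to mesh $\tau$. We use \eqref{cont} to pass to the $\hat Y_j$, apply the chain rule, and then pass back. This gives
$$h\big((U^\circ)^T\tilde X\,\big|\,\tilde\mu\big)\ge\sum_{j=1}^mh\big(Y_j+\sigma g\,\big|\,\hat\mu,\hat Y_1,\dots,\hat Y_{j-1}\big)-O(1).$$
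The conditioning variables in the $j$-th term have entropy $O(mn\log n)$. The $j$-th column of $X$ is independent of them and of $(M^\circ,U^\circ)$, jointly. So $\Vc(a)$ applies to $M^\circ$, and each term has deficit at most $n^{1-c}$.

Changing the reference variance from $1+\sigma^2$ to $1$ costs at most $mn\sigma^4$ in relative entropy. The independent corner $\tilde K$ costs $O(m^2\log n)$. This proves the first bound.

The vector $\tilde\mu$ is rigid, has gaps at least $\tau$, and has Lebesgue density at most $\tau^{-n}$. By Lemma \ref{energy}, $\log f\le\varphi^Cn$, and the second bound follows.
\end{proof}

\subsection{Proof of (ii)}

We use the construction above with $4b\le a-a'$, and put $\sigma':=n^{-a'}$.

For GOE, the matrix $U_S$ consists of $m$ rows of a Haar orthogonal matrix. By Lemma \ref{reg}, the law of $\tilde U_S$ has relative entropy $\prec n$ with respect to this law. A standard Gaussian $m\times n$ matrix factors as $LO$, where $O$ consists of $m$ Haar rows and $L$ is an independent lower triangular matrix. The entries of $L$ are independent, with $L_{ii}\sim\chi_{n-i+1}$ and $L_{ij}\sim N(0,1)$ for $i>j$.

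Condition $L$ to lie entrywise within $\tau$ of $\sqrt n\,\mathrm{Id}$. This event has probability $\exp(-O(m^2\log n))$. With this $L$, independent of everything else, put $\Gamma:=L\tilde U_S$. Then $D(\Gamma\|\mathcal N)\prec n$ and $\|\Gamma\|_\HS^2=mn+O(1)$. Hence
\begin{equation}\label{gamma}
h(\Gamma+\sigma'g)\ge\frac{mn}2\log\big(2\pi e(1+\sigma'^2)\big)-\varphi^Cn.
\end{equation}

Next we compare $\tilde U_S$ with $U_S$, working on an event of overwhelming probability. Up to an error of norm $O(n\tau)$, we have $\tilde M-M=VTV^T$, where
$$V=\begin{pmatrix}\mathrm{Id}_m&0\\0&g/\sqrt n\end{pmatrix},\qquad T=\sigma\sqrt n\begin{pmatrix}0&\mathrm{Id}_m\\\mathrm{Id}_m&0\end{pmatrix}$$
and $g$ is the noise in $\tilde X$. Lemma \ref{cluster} applies with $d=2m$. It shows that no eigenvalue crosses a contour $\mathcal C_I$ along the segment from $M$ to $\tilde M$. It also shows that on $\mathcal C_I$ the $S\times S$ blocks of the two resolvents differ by $\prec\sigma m^2/\sqrt n$.

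Put $\Theta:=\sqrt nU_S^I$ and $\tilde\Theta:=\sqrt n\tilde U_S^I$. Integrating over $\mathcal C_I$ gives
$$\eps:=\|\tilde\Theta\tilde\Theta^T-\Theta\Theta^T\|\prec\sigma m^2,$$
and in particular $\eps=o(1)$. By \eqref{sample}, all $|I|$ singular values of $\Theta$ are $(1+o(1))\sqrt m$. Let $\Theta^+$ be its pseudoinverse, and put $N:=\Theta^+\tilde\Theta$. Then $NN^T=\mathrm{Id}+O(\eps)$ and $\tilde\Theta N^T=\Theta+O(\eps)$. So the square matrix $N$ is within $O(\eps)$ of an orthogonal matrix $O_I$, and $\tilde\Theta=\Theta O_I+O(\eps\sqrt m)$.

The block diagonal orthogonal matrices with blocks of size at most $\varphi^C$ have a $\tau$-net whose cardinality has logarithm $\prec n$. Let $\hat O$ be a point of the net nearest to $\bigoplus_IO_I$, chosen arbitrarily on the exceptional event. Then
$$H(\hat O)\prec n,\qquad\E\|\sqrt nU_S\hat O-\Gamma\|_\HS^2\prec\sigma^2m^5n.$$
By the rotation invariance of $g$ and \eqref{cont},
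\begin{align*}
h(\sqrt nU_S+\sigma'g)&\ge h(\sqrt nU_S\hat O+\sigma'g\,|\,\hat O)\ge h(\sqrt nU_S\hat O+\sigma'g)-H(\hat O)\\
&\ge h(\Gamma+\sigma'g)-\varphi^C(n+m^3n\sigma/\sigma').
\end{align*}
With \eqref{gamma}, this gives $\Df_{\sigma'}(\sqrt nU_S)\prec n$. By exchangeability the same holds for every set $S$ of size $m$.

Now let $H(Z)\le n^{1+b/4}$ and $k\le n^{b/4}$. By \eqref{side}, $\Df_{\sigma'}(\sqrt nU_S|Z)\le2n^{1+b/4}$ for every $S$ of size $m$. Choose $\lfloor m/k\rfloor$ disjoint random sets of size $k$ inside a random set of size $m$. By superadditivity, the average deficit of a set of size $k$ is $O(n^{1-b/2})$. This proves $\Rw(a')$ with constant $b/4$.

\subsection{Proof of (iii)}

Assume $\Rw(a)$ with a constant $c\le1/4$, and let $H(Z)\le n^{1+c/2}$. Put
$$\sigma_1:=n^{-1/2+c/4},\qquad\sigma_0:=n^{-a-1/3}.$$
Let $y'$ be an independent copy of $y$, and put $s:=y'-y$. Let $\hat Y$ be the rounding of $Y$ to mesh $n^{-a-10}$. We will condition on $y$ and $y'$, and may assume that their coordinates are at most $\varphi$ in size. This conditioning does not change the law of $(M,U,Z)$, and under it $Z':=(Z,\hat Y)$ has entropy at most $n^{1+c}$. So $\Rw(a)$ applies to $Z'$.

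\emph{Step 1: resolution $\sigma_1$.} Let $F\in\mathcal F_{\sigma_1}$ depend on $Z$. Exchanging $y_j$ and $y_j'$ shows that
$$\E\,Y\cdot\nabla F(Y)=\frac12\sum_j\E\,s_jr_j\cdot\big(\nabla F(Y+s_jr_j)-\nabla F(Y)\big).$$
Up to $O(1)$, the right side is $\frac12\sum_j\E\phi_j(r_j)$, where
$$\phi_j(v):=s_jv\cdot\big(\nabla F(\hat Y+s_jv)-\nabla F(\hat Y)\big).$$
Condition on $y,y'$. By (b) and the case $k=1$ of $\Rw(a)$, there are vectors $\zeta_j\sim N(0,\mathrm{Id}/n)$, each independent of $Z'$, with
$$\frac1n\sum_j\E|r_j-\zeta_j|^2=O(n^{-c}+n^{-2a}).$$
Since $|\phi_j(v)-\phi_j(v')|\le s_j^2|v-v'|(|v|+|v'|)$, replacing each $r_j$ by $\zeta_j$ costs $\prec n^{1-c/2}+n^{1-a}$ in total. Gaussian integration by parts gives
$$\E\phi_j(\zeta_j)=\frac{s_j^2}n\,\E\Delta F(\hat Y+s_j\zeta_j).$$
As $\Delta F$ is $\sqrt n/\sigma_1$-Lipschitz, replacing its argument by $Y$ costs $\prec\sqrt n/\sigma_1$ in total. We now average over $y,y'$, using $|\Delta F|\le n$ and $\E\big||s|^2/2n-1\big|=O(n^{-1/2})$. The result is
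$$\mathcal S_{\sigma_1}\prec n^{1-c/4}+n^{1-a}.$$
By Lemma \ref{stein}, $\Df_{\sigma_1}(Y|Z)\le n^{1-c'}$ for some $c'>0$. If $\sigma_0\ge\sigma_1$ we are done, so assume $\sigma_0<\sigma_1$.

\emph{Step 2: from $\sigma_1$ to $\sigma_0$.} For a set $S$ of size $k:=\lfloor n^c\rfloor$, put $Y':=Y+\sum_{j\in S}s_jr_j$. Then $(Z,Y')$ has the same law as $(Z,Y)$. By (d),
\begin{equation}\label{incr}
\Df_{\sigma_0}(Y|Z)-\Df_{\sigma_1}(Y|Z)\le h(Y'+\sigma_1g|Z',y,y')-h(Y'+\sigma_0g|Z',y,y').
\end{equation}
Put $w^2:=\frac1n\sum_{j\in S}s_j^2$. With overwhelming probability $k/n\le w^2\le3k/n$. By the upper bound in (d), we may ignore the other values of $y,y'$.

Fix $y,y'$. Then $Y'=Y+wX$, where $X$ is a linear combination of the rows of $\sqrt nU_S$ with a fixed unit vector of coefficients. In particular $|X|^2=n$. By \eqref{cont}, we may replace $Y$ by $\hat Y$ at a cost of $O(1)$, and $\hat Y$ is a function of $Z'$. Since $wn^{-a}\le\sigma_0$, we have
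\begin{align*}
h(wX+\sigma_1g|Z')&\le\frac n2\log\big(2\pi e(w^2+\sigma_1^2)\big),\\
h(wX+\sigma_0g|Z')&\ge\frac n2\log(2\pi ew^2)-\Df_{n^{-a}}(\sqrt nU_S|Z').
\end{align*}
Here $\sigma_1^2/w^2=O(n^{-c/2})$. Averaging over $S$ and using $\Rw(a)$, we see that the left side of \eqref{incr} is $O(n^{1-c/2})$. This proves (iii), and with it Proposition \ref{allscales}.

\section{Proofs of Theorems \ref{thm-ent} and \ref{thm-weyl}}\label{sec-ent}

Let $m=\lfloor n^b\rfloor$ with $0<b<1/2$ fixed, let $S=\{1,\dots,m\}$, and let $\delta_0=n^{-B}$ with $B\ge1$ fixed. Call a symmetric matrix \emph{good} if its spectrum is rigid, all its gaps are at least $\delta_0$, and the projection $P:=U_S^TU_S$ obeys
\begin{equation}\label{flat}
\max_{k,l}\Big|\frac nmP_{kl}-\mathbf 1_{k=l}\Big|\le m^{-1/3}.
\end{equation}
The next proposition says that the spectrum almost forgets a minor once $m$ Gaussian rows and columns are attached to it.

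\begin{proposition}[Loss of memory]\label{memory}
Let $\mu(G)$ be the spectrum of $G$ with the rows and columns in $S$ removed. There is $c>0$ such that, for every $f\ge0$ with $\E f(\mu(G))=1$,
$$\E\big[f(\mu(G))\,\mathbf 1_{G\text{ good}}\,\big|\,\lambda(G)\big]\le\exp(n^{1-c}).$$
\end{proposition}

\begin{proof}
Given $\lambda(G)=x$, the matrix $P$ is a uniformly random projection of rank $m$. Moreover $\mu(G)=\mu(x,P)$ is the spectrum of the compression of $\diag(x)$ to $\ker P$. Put $\bar f(x):=\int f(\mu(x,P))\,dP$, so that $\int\bar fq=1$. Fix a rigid $x$ with gaps at least $\delta_0$.

\emph{Step 1: moving the spectrum with the minor fixed.} For a strictly increasing $x'$, put $v:=x'-x$ and $x(s):=x+sv$, and define
$$\kappa(s):=\max_k\sum_{l\ne k}\frac{|v_k|+|v_l|}{|x_k(s)-x_l(s)|}.$$
Call $x'$ \emph{accessible} if $\int_0^1\kappa\le m^{1/10}$. We claim that for accessible $x'$,
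\begin{equation}\label{harnack}
\int_{P\text{ obeys }\eqref{flat}}f(\mu(x,P))\,dP\le\exp(nm^{-1/5})\,\bar f(x').
\end{equation}

Put $d_k:=v_k/2P_{kk}$, and let $\Omega$ be the antisymmetric matrix with
$$\Omega_{kl}:=\frac{(d_k+d_l)P_{kl}}{x_k(s)-x_l(s)}\qquad(k\ne l).$$
Consider the flow $\dot P=[\Omega,P]$. Its solution is $P(s)=WP(0)W^T$, where $\dot W=\Omega W$ and $W(0)=\mathrm{Id}$. With $\Lambda:=\diag(x(s))$, we have
$$\frac d{ds}(W^T\Lambda W)=W^T(\dot\Lambda+[\Lambda,\Omega])W=W^T\big(\diag(d)P+P\diag(d)\big)W.$$
The right side has zero compression to $\ker P(0)$. Hence $\mu(x(s),P(s))$ is constant.

Write $\frac nmP=\mathrm{Id}+E$ and $\eps(s):=\max_{k,l}|E_{kl}|$. As long as $\eps\le1/2$, we have $\sum_l|\Omega_{kl}|\le\kappa\eps$ for each $k$. Since $\dot E=[\Omega,E]$, it follows that $\dot\eps\le2\kappa\eps^2$. So if $P(0)$ obeys \eqref{flat}, the flow exists up to time $1$, and $\eps\le2m^{-1/3}$ throughout.

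It remains to bound the Jacobian. Our vector field is $\sum_{k<l}\Omega_{kl}\mathcal R_{kl}$, where $\mathcal R_{kl}$ generates rotations in the $(k,l)$ plane. Each $\mathcal R_{kl}$ preserves $dP$, so the divergence is $\sum_{k<l}\mathcal R_{kl}\Omega_{kl}$. We compute
$$\mathcal R_{kl}\frac{P_{kl}}{P_{kk}}=\frac{P_{ll}-P_{kk}}{P_{kk}}-\frac{2P_{kl}^2}{P_{kk}^2}=O(\eps),$$
and similarly for $P_{kl}/P_{ll}$. The divergence is therefore $O(n\kappa\eps)$, and the time one map has Jacobian at least $\exp(-nm^{-1/5})$. This map is injective, so \eqref{harnack} follows by a change of variables.

\emph{Step 2: many spectra are accessible.} Put $\theta:=m^{-1/100}$ and $\ell:=\lfloor\theta n\rfloor$. We show that the accessible vectors have $q$-measure at least $\exp(-\varphi^C\theta n)$. Integrating \eqref{harnack} against $q(x')\,dx'$ then proves the proposition.

Let $\mathcal B$ be the set of all $y^\theta$ with $y$ ordered and rigid. By Lemma \ref{energy}, $\int_{\mathcal B}q\ge\exp(-\varphi^C\theta n)$. For $y\in\mathcal B$, define $z=z(y)$ by $z_k:=x_k$ if $\hat k\le\ell$, and $z_k:=y_k$ if $\hat k>2\ell$. For $\ell<k\le2\ell$ put
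$$z_k:=\max\big(y_k,\ x_\ell+(k-\ell)\theta n^{-1/2}\big),$$
and make the symmetric definition near the upper edge. By rigidity $z_{2\ell}=y_{2\ell}$. Hence $z$ is ordered and rigid, and every gap adjacent to an index with $\hat k>\ell$ is at least $\theta n^{-1/2}$.

Let $\mathcal A$ be the set of $x'$ such that, for some $y\in\mathcal B$, one has $x'_k=y_k$ when $\hat k>2\ell$, and $|x'_k-z_k(y)|\le\delta_0/n$ otherwise. Such an $x'$ is rigid and has gaps at least $\delta_0/2$. By Lemma \ref{energy}, $q(x')\ge e^{-\varphi^C\ell}q(y)$ for every $y\in\mathcal B$ that agrees with $x'$ on $\{\hat k>2\ell\}$. With these coordinates fixed, the slice of $\mathcal A$ has volume at least $(\delta_0/n)^{4\ell}$, while the slice of $\mathcal B$ has volume at most $1$. Thus $\int_{\mathcal A}q\ge\exp(-\varphi^C\theta n)$, for a larger $C$.

Finally, we check that each $x'\in\mathcal A$ is accessible. The pairs with $\hat k,\hat l\le\ell$ contribute $O(1)$ to $\kappa$. Every other pair has
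$$|v_k|+|v_l|\prec\theta^{-1/3}n^{-1/2},\qquad|x'_k-x'_l|\ge\tfrac12\theta n^{-1/2}.$$
By \eqref{count}, the second bound improves to $|x'_k-x'_l|\ge\varphi^{-C}\theta n^{-1/2}|k-l|$. Hence
$$|x_k(s)-x_l(s)|\ge\big((1-s)\delta_0+s\varphi^{-C}\theta n^{-1/2}\big)|k-l|.$$
Summing over $l$ and integrating in $s$, we get $\int_0^1\kappa\prec\theta^{-4/3}=m^{1/75}$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm-ent}}

By Proposition \ref{allscales}, we may perform the construction of Section \ref{sec-reg} with $a=A+10$. Then $\|\tilde M-M\|\le n^{-A-9}$ with overwhelming probability. We claim that $\tilde M$ is good with probability $1-O(n^{-10})$ if $B$ is large.

Rigidity is inherited from $M$. Each eigenvector of $\tilde M$ lies within $n^{-8}$ of the span of the eigenvectors of $M$ in the corresponding cluster. Clusters have size $\prec1$, so \eqref{flat} follows from \eqref{sample}.

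For the gaps we use Minami's estimate \cite{Min,CGK}. It states that if independent variables with densities at most $\tau^{-1}$ are added to the diagonal of a fixed symmetric $n\times n$ matrix, then a given interval of length $\eps$ contains at least two eigenvalues with probability $O((n\eps/\tau)^2)$. After conjugation by $\mathrm{Id}_m\oplus U^\circ$, the variables $\tau\upsilon_{ii}$ and $\tau\upsilon_l$ play this role for $\tilde M$. A union bound shows that a gap below $\delta_0$ occurs in $[-n,n]$ with probability $O(n^3\delta_0/\tau^2)$. This proves the claim.

Let $\lambda^*:=\lambda(\tilde M)$ if $\tilde M$ is good. Otherwise, sample $\lambda^*$ from the law of $\lambda(\tilde M)$ conditioned on goodness. Only the entropy bound remains to be checked.

Let $\psi$ be the positive part of the logarithm of the density of $\lambda^*$ relative to $q$, so that $\int e^\psi q\le2$. Both the spectrum and goodness are functions of the triple in Section \ref{sec-reg}. By the variational inequality for relative entropy,
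\begin{align*}
\P(\tilde M\text{ good})\,D(\lambda^*\|q)&\le\E_{\mathsf P}[\psi(\lambda)\mathbf 1_{\rm good}]\\
&\le D(\mathsf P\|f\mathsf Q)+\log\big(1+\E_{\mathsf Q}[fe^{\psi(\lambda)}\mathbf 1_{\rm good}]\big).
\end{align*}
Lemma \ref{reg} and Proposition \ref{memory} bound the right side by $n^{1-c'}$ for some $c'>0$. \qed

\subsection{Proof of Theorem \ref{thm-weyl}}

Write $\lambda=\lambda(M)$, and let $\mathcal L$ be the logarithm appearing in the theorem. Apply Theorem \ref{thm-ent} with exponent $A+2$. Outside an event of probability $n^{-9}$, the cell containing $\lambda$ confines $\lambda^*$ to a cube of side $\delta(1+2n^{-2})$. On that event $\lambda^*$ still lies in the box \eqref{rigid}. Hence
$$h(\lambda^*)\le-\E\log p_\delta(\lambda)+n\log\delta+O(1).$$
Moving each coordinate of a rigid vector by at most $\delta n^{-2}$ changes $\log q_\delta$ by $O(1)$. On the exceptional event we use the crude bound $\log q_\delta(x)=O(n^2\log n+n|x|^2)$. Since $q\le q_\delta$, we obtain
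$$h(\lambda^*)=-\E\log q(\lambda^*)-D(\lambda^*\|q)\ge-\E\log q_\delta(\lambda)-n^{1-c}-O(1).$$
Together these bounds give $\E\mathcal L\le n^{1-c}+O(1)$.

It now suffices to show that $\E e^{-\mathcal L}=O(1)$. Let $x$ be ordered, let $x'$ lie in the same cell, and put $x''_k:=x'_k+3k\delta$. Then $x''_l-x''_k\ge x_l-x_k+\delta$ for $k<l$. Also $|x''-x|^2=O(n^3\delta^2)$, and $A\ge3$. It follows that
$$q_\delta(x)\le Ce^{|x''|^2/2n^2}q(x'').$$
Average over $x'$, and sum over the cells that $\lambda$ visits with positive probability. This gives
\begin{equation}\label{expmom}
\E e^{-\mathcal L}\le C\int_\Xi e^{|x|^2/2n^2}q(x)\,dx,
\end{equation}
where $\Xi$ is a fixed translate of the union of these cells. Under $q$, the variable $|x|^2/2$ is chi-squared with $n(n+1)/2$ degrees of freedom, so the integral is $O(1)$. Decreasing $c$ completes the proof. \qed

\section{Proofs of Theorems \ref{thm-gaps} and \ref{thm-four}}\label{sec-couple}

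The entropy bound lets us upgrade any coupling that beats the mean spacing by a small power of $n$.

\begin{lemma}[Upgrading a coupling]\label{upgrade}
For each $0<c<1$ there is $c'>0$ with the following property. Let $X,X'$ be ordered rigid random vectors, each with relative entropy at most $n^{1-c}$ with respect to $q$. Suppose they can be coupled so that the expected number of coordinates differing by more than $n^{-1/2-c}$ is at most $n^{1-c}$. Then they can be coupled so that the expected number of unequal coordinates is at most $n^{1-c'}$. The same holds with gaps in place of coordinates, in both hypothesis and conclusion.
\end{lemma}

\begin{proof}
Put $\kappa:=n^{-1/2-c/2}$ and $\theta:=n^{-c/6}$. Take $\ell:=1$ in the case of coordinates, and $\ell:=\lfloor n^{c/6}\rfloor$ in the case of gaps. Define $z_k:=X_k$ if $\ell$ divides $k-1$, and $z_k:=X_k-X_{k-1}$ otherwise. This linear change of variables preserves volume. Define $z'$ from $X'$ in the same way.

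Let $[z]$ be the lower corner of the cell containing $z$ in a translate of the grid $\kappa\Z^n$. By averaging over translates, we can fix one for which $[z]$ and $[z']$ differ in $O(n^{1-c/6})$ coordinates on average.

Let $z^\sharp$ be uniformly distributed in the cell of $z$, and let $X^\sharp$ correspond to $z^\sharp$. Then $\|X^\sharp-X\|_\infty\le\ell\kappa$. The vector $X^\theta$ has gaps at least $\theta n^{-1/2}$, and $\ell\kappa\le n^{-c/6}\theta n^{-1/2}$. So $X^\flat:=(1-\theta)X^\sharp+\theta\gamma$ is ordered. By \eqref{weyl} and Lemma \ref{energy},
$$\log q(X^\flat)\ge\log q(X^\theta)-O(n^{1-c/6}\log n)\ge\log q(X)-\varphi^Cn^{1-c/6}.$$
Consequently
$$h(X^\sharp)+n\log(1-\theta)=h(X^\flat)\le-\E\log q(X^\flat)\le h(X)+n^{1-c}+\varphi^Cn^{1-c/6}.$$

Now $h(X^\sharp)-h(X)$ is the mean relative entropy of the law of $z$ given $[z]$, with respect to the uniform law on the cell. By (c), there is a uniform vector $\upsilon\in[0,1]^n$, independent of $[z]$, such that $z$ and $[z]+\kappa\upsilon$ differ in $\prec n^{1-c/12}$ coordinates on average. The same is true of $z'$.

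To build the new coupling, sample $([z],[z'])$ from the given coupling, and sample a single independent $\upsilon$. Then sample $z$ given $([z],\upsilon)$, and $z'$ given $([z'],\upsilon)$.
\end{proof}

We apply the lemma to $X=\lambda^*$ from Theorem \ref{thm-ent}, and to the vector $X'$ obtained by conditioning $\lambda(G)$ to be rigid. The latter can be taken equal to $\lambda(G)$ with overwhelming probability. Once the hypothesis of the lemma is checked, the required coupling of $M$ and $G$ follows by gluing couplings and applying Markov's inequality.

\subsection{Proof of Theorem \ref{thm-gaps}}

Couple $x=\lambda^*$ and $y=\lambda(G)$ optimally for $W_2$, and put $\mathcal H:=-\log q$. By (a),
$$\frac{h(x)+h(y)}2\le h\Big(\frac{x+y}2\Big)\le\E\,\mathcal H\Big(\frac{x+y}2\Big).$$
Also $h(y)=\E\mathcal H(y)$ and $h(x)\ge\E\mathcal H(x)-n^{1-c}$. Therefore
$$\E\Big[\frac{\mathcal H(x)+\mathcal H(y)}2-\mathcal H\Big(\frac{x+y}2\Big)\Big]\le n^{1-c}.$$
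Every term of $\mathcal H$ is convex. Keeping only the terms for consecutive indices, we get
$$\E\sum_k\log\frac{\gap_k(x)+\gap_k(y)}{2\sqrt{\gap_k(x)\gap_k(y)}}\le n^{1-c}.$$
So on average only $O(n^{1-c/2})$ indices have $|\gap_k(x)/\gap_k(y)-1|>n^{-c/4}$. By rigidity, $\gap_k(y)\prec n^{-1/2+c/8}$ whenever $\hat k\ge n^{1-3c/8}$. This verifies the hypothesis of Lemma \ref{upgrade} for gaps, with a smaller constant. \qed

\subsection{Proof of Theorem \ref{thm-four}}

We start with a derivative bound that requires no lower bound on the gaps. We give the symmetric matrices the Hilbert--Schmidt norm, and call a function or a law \emph{invariant} if orthogonal conjugation preserves it.

\begin{lemma}[Derivatives of invariant functions]\label{deriv}
Let $\Phi$ be smooth and invariant, with $\|\nabla^2\Phi\|\le1$. Let $M$ have rigid spectrum, with $u_k(j)\prec n^{-1/2}$ for all $j,k$, and suppose that $|\nabla\Phi(M)|\prec1$. Let $E$ be the matrix with entries $1$ at $(i,j)$ and $(j,i)$, and $0$ elsewhere. For $2\le p\le5$ and real $|z|\le\varphi$,
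$$\frac{d^p}{dz^p}\Phi(M+zE)\prec n^{-p/2}\Big(1+\max_{2\le k\le p}\sup\|\nabla^k\Phi\|\Big),$$
where $\|\cdot\|$ is the operator norm of a multilinear form.
\end{lemma}

\begin{proof}
Lemma \ref{cluster} applies to the perturbation $zE$, with $d\le2$, for all complex $|z|\le\varphi^{-C}\sqrt n$. Let $\Pi_I(z)$ be the Riesz projection of $M+zE$ for the contour $\mathcal C_I$, and let $\lambda_I$ be an eigenvalue of $M$ in the cluster $I$. Put
$$N_I:=(U^I)^T\Pi_I(z)U^I,\qquad K_I:=(U^I)^T(M+zE-\lambda_I)\Pi_I(z)U^I.$$
Contour integration gives $\|N_I-\mathrm{Id}\|\le1/2$ and $\|K_I\|\prec n^{-1/2}$, if $C$ is large. Hence
$$B(z):=\bigoplus_I\big(\lambda_I+N_I^{-1/2}K_IN_I^{-1/2}\big)$$
is analytic in this disc, with $\|B(z)-B(0)\|_\HS\prec1$. By Cauchy's estimates, $\|B^{(k)}(z)\|_\HS\prec n^{-k/2}$ for $|z|\le\varphi$ and $1\le k\le5$.

For real $z$, the columns of the matrices $\Pi_I(z)U^IN_I^{-1/2}$ form an orthonormal basis, in which $M+zE$ becomes $B(z)$. Thus $\Phi(M+zE)=\Phi(B(z))$ and $|\nabla\Phi(B(z))|\prec1$. The chain rule finishes the proof.
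\end{proof}

Assume the moment conditions. By Lemma \ref{upgrade} and Markov's inequality, it suffices to show that
\begin{equation}\label{w2}
W_2(\lambda(M),\lambda(G))\le n^{-c'}\quad\text{for some }c'>0.
\end{equation}
Let $M_t:=e^{-t}M+\sqrt{1-e^{-2t}}\,G$ with $G$ independent of $M$. Let $\nu_t$ be the law of a Haar conjugate of $M_t$. By the Hoffman--Wielandt inequality, the $W_2$ distance between two invariant laws equals the distance between the laws of their spectra. Their relative entropy also equals that of their spectra.

Take $\lambda^*$ and $c$ from Theorem \ref{thm-ent} with exponent $2$. The invariant law with spectrum $\lambda^*$ is within $1/n$ of $\nu_0$ in $W_2$, and the Ornstein--Uhlenbeck flow contracts $W_2$. Put $t_0:=n^{-1+c/2}$. Fact (b) gives
$$W_2(\nu_0,\nu_{t_0})=O(n^{-c/4}).$$
Also $W_2(\nu_t,\nu_\infty)\le1/n$ for $t\ge10\log n$. So \eqref{w2} follows by dyadic summation once we prove that
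\begin{equation}\label{dyadic}
W_2(\nu_t,\nu_{2t})^2\prec(nt)^{-1/2}\qquad(t_0\le t\le10\log n).
\end{equation}

The $M_t$ are Wigner matrices with uniform constants, so $W_2(\nu_t,\nu_{2t})\prec1$ by rigidity. Take $F$ from Lemma \ref{dual} for $\nu_t,\nu_{2t}$. After averaging over conjugations, we may assume that $F$ is invariant. Then $|\nabla F|$ is invariant and $1$-Lipschitz, and $\E|\nabla F(M_t)|\prec1$. Any two rigid vectors are at distance $\prec1$, so $|\nabla F|\prec1$ at every matrix with rigid spectrum.

For $t\le s\le2t$, put $\Phi(N):=\E F(e^{-s}N+\sqrt{1-e^{-2s}}\,G)$. Since $\E|\nabla\Phi(M)|\le\E|\nabla F(M_s)|\prec1$, the same argument gives $|\nabla\Phi|\prec1$ at every matrix with rigid spectrum. Gaussian smoothing gives $\|\nabla^2\Phi\|\le1$ and $\|\nabla^k\Phi\|=O(t^{1-k/2})$ for $3\le k\le5$. Writing $\partial_{ij}$ for the derivative in the entry $M_{ij}=M_{ji}$, we have
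$$\frac d{ds}\E F(M_s)=\sum_{i\le j}\E\big[(1+\mathbf 1_{i=j})\partial_{ij}^2\Phi(M)-M_{ij}\partial_{ij}\Phi(M)\big].$$
In each term, Taylor expand $\Phi$ in $M_{ij}$ about zero. By the moment conditions, the Taylor polynomial of degree four contributes nothing when $i<j$, and that of degree two contributes nothing when $i=j$. Lemma \ref{deriv} bounds the remainders with overwhelming probability. Hence
$$\frac d{ds}\E F(M_s)\prec n^2\cdot n^{-5/2}t^{-3/2}+n\cdot n^{-3/2}t^{-1/2}.$$
Integrating over $[t,2t]$ proves \eqref{dyadic}, and with it the first part of the theorem.

Conversely, suppose that the coupling exists. We use rigidity for the exceptional indices, and find that with probability $1-o(1)$,
$$\sum_k|\lambda_k(M)-\lambda_k(G)|\prec1+n^{1/2-2c/3}.$$
So $n^{-1/2}(\tr M-\tr G)$ and $n^{-1}(\tr M^2-\tr G^2)$ tend to zero in probability. By the central limit theorem, $n^{-1/2}\tr M$ and $n^{-1}(\tr M^2-n^2)$ have Gaussian limits with variances $\E\tilde\xi^2$ and $2(\E\xi^4-1)$. These must equal the GOE values $2$ and $4$. \qed

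\section{Arithmetic obstructions}\label{sec-arith}

Suppose now that $M$ has integer entries. Then
$$\sum_{k<l}(\lambda_l-\lambda_k)^2=n\tr M^2-(\tr M)^2$$
is an integer, and it is determined by the gaps. For GOE this quantity is $2n$ times a chi-squared variable with $n(n+1)/2-1$ degrees of freedom, so it is asymptotically uniform modulo $1$. If all the gaps of two rigid spectra agree to within $n^{-4}$, their two values differ by $O(n^{-1/2})$. So for $A\ge4$, the exceptional set in Theorem \ref{thm-gaps} is non-empty with probability $1-o(1)$ under every coupling.

Similarly, $\tr M$ is an integer. Hence, on the set $\Xi$ in \eqref{expmom}, the sum of the coordinates lies within $n\delta$ of a fixed translate of $\Z$. Under the measure proportional to $e^{|x|^2/2n^2}q$, this sum is Gaussian with variance comparable to $n$. So $\E e^{-\mathcal L}=O(n\delta)$, and Jensen's inequality gives
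$$\E|\mathcal L|\ge(A-1)\log n-O(1).$$

Heuristically, the integrality of $\tr M^k$ can be detected at resolution $n^{-A}$ only when $k=O(A)$, and each such constraint costs $O_A(\log n)$ in entropy. We see no other obstruction. This suggests the following statement, which our argument does not prove.

\begin{conjecture}[Sharp error term]
The bound $n^{1-c}$ in Theorem \ref{thm-weyl} can be replaced by $O_A(\log n)$.
\end{conjecture}

\end{document}
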